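\documentclass[11pt,hidelinks]{article}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{hyperref}
\usepackage{dsfont}
\usepackage[title]{appendix}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\inv}{^{-1}}
\newcommand{\1}{\mathds{1}}
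\providecommand{\norm}[1]{\lVert#1\rVert}

\title{A maximum principle for percolation, \\
and mean-field behaviour without a small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $d_0$ such that critical Bernoulli bond percolation satisfies the triangle condition, and hence has mean-field critical exponents, on every Cayley graph whose growth dimension exceeds $d_0$. This includes $\Z^d$ with an arbitrary finite generating set for $d>d_0$, as well as every Cayley graph of superpolynomial growth. On the same graphs, the critical Ising model satisfies the bubble condition. Unlike the lace expansion, our proof needs no small parameter. Its main ingredient is a correlation inequality, valid on every graph, which states that the percolation two-point function obeys the maximum principle of potential theory up to a factor $18$. We use it to show that if mean-field behaviour fails, then level sets of the two-point function resemble approximate groups.
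\end{abstract}

\section{Maximum principle and mean-field behaviour}
\label{sec:intro}

\subsection{Introduction}

Above the upper critical dimension, the two-point function $G$ of a statistical mechanical model should behave like the Green function of a random walk. The lace expansion makes this precise by producing a convolution equation $F*G=\delta$. The deconvolution theorem of Liu and Slade \cite{LS24a}, which simplifies earlier work in \cite{Hara08,HHS03}, then gives Gaussian decay of $G$. As is pointed out in \cite{LS24a}, the hypotheses on $F$ are verified with the help of a small parameter. Universality predicts that this parameter is unnecessary: percolation should have mean-field behaviour on every transitive graph of dimension greater than six, whatever its local structure.

For percolation, mean-field critical exponents follow from the triangle condition \cite{AN84,BA91}. On $\Z^d$, this has been proved for sufficiently spread-out models with $d>6$ \cite{HS90a}, and for the nearest-neighbour model with $d\ge 11$ \cite{FH17}. Recent alternatives to the lace expansion also use a small parameter \cite{DMPS26}, or reduce the problem to a finite-size criterion \cite{Blan26}. Large $d$ does not by itself supply a small parameter. For example, if we add the steps $\pm 2e_1,\ldots,\pm Le_1$ to the nearest-neighbour steps, then the random walk triangle diagram diverges as $L\to\infty$, for every $d$. We know of no dimension in which the triangle condition had been proved for all finite generating sets. Beyond $\Z^d$, it has been proved under geometric hypotheses such as strong nonamenability \cite{Scho01}, hyperbolicity \cite{Hutc19}, or nonunimodularity \cite{Hutc20}. For the Ising model, the infrared bound \cite{FSS76} needs no small parameter, but relies on reflection positivity.

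We prove the triangle condition for percolation, and the bubble condition for the Ising model, on \emph{every} Cayley graph whose growth dimension exceeds an absolute constant. By Gromov's theorem, this leaves only virtually nilpotent groups of bounded dimension.

In place of a convolution equation, we use another property of Green functions, namely that they give the first two moments of local times. For the Ising model, the role of the local time is played by a random current cluster, via the switching lemma \cite{Aize82,AD21}. Our main new idea is the construction of local times for percolation. It uses a depth-first exploration of the cluster, and is inspired by Gladkov's proof of his three-point inequality \cite{Glad24}. The second moment method, as in the capacity estimates of \cite{BPP95}, then gives a maximum principle. The maximum principle and the Breuillard--Green--Tao theorem \cite{BGT12} together force the critical two-point function to decay quickly. Approximate groups have been applied to percolation before, in a different way, e.g., in \cite{HT21}.

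Our results do not reach the predicted threshold. We have not computed the absolute constant, and we do not improve on $d\ge 11$ for the nearest-neighbour model. Also, we prove decay in the $\ell^q$ sense, rather than an asymptotic formula as in \cite{LS24a}.

\medskip\noindent
{\bf Notation:}
Throughout, $\Gamma$ is an infinite group with identity $o$ and a finite symmetric generating set $S$. The ball of radius $n$ about $o$ in the Cayley graph is $\Lambda_n$. The \emph{growth dimension}
\begin{equation}
\dim\Gamma=\limsup_{n\to\infty}\frac{\log|\Lambda_n|}{\log n}\in[1,\infty]
\end{equation}
does not depend on $S$, and is unchanged on passing to a subgroup of finite index. For a kernel $G$, we write $Gf(x)=\sum_yG(x,y)f(y)$. A function $G$ on $\Gamma$ is identified with the kernel $G(x,y)=G(x\inv y)$, whose operator norm on $\ell^2(\Gamma)$ is $\norm{G}_{2\to2}$. The integral of $Y$ with respect to a measure $\nu$ is $\nu[Y]$.

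\subsection{Maximum principle and decay theorem}

\begin{definition}
\label{def:LT}
Let $V$ be a countable set, let $G:V\times V\to[0,1]$ be symmetric with $G(x,x)=1$, and let $K\ge0$. We say that $G$ \emph{has local times with constant $K$} if, for all $a,b\in V$, there is a measure $\nu_{ab}$ on $[0,\infty)^V$ under which the coordinates $(Y_z)_{z\in V}$ satisfy
\begin{align}
\label{eq:first}
\nu_{ab}[1]&=G(a,b),\qquad \nu_{ab}[Y_z]=G(a,z)G(z,b),\\
\label{eq:second}
\nu_{ab}[Y_zY_w]&\le G(z,w)\big(\xi+\xi'+K\sqrt{\xi\xi'}\big)
\end{align}
for all $z,w\in V$, where $\xi=G(a,z)G(w,b)$ and $\xi'=G(a,w)G(z,b)$.
\end{definition}

For the Green function of a continuous-time random walk, with $Y_z$ the time spent at $z$ by a path from $a$ to $b$, these are Kac's moment formulas, and \eqref{eq:second} is an equality with $K=0$. We always write
\begin{equation}
\kappa=K+2,
\end{equation}
so that the right-hand side of \eqref{eq:second} is at most $\frac{\kappa}{2}G(z,w)(\xi+\xi')$.

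\begin{proposition}[Maximum principle]
\label{prop:max}
Suppose that $G$ has local times with constant $K$, and let $f,g\ge0$ have finite support. If $Gg\le Gf$ on the support of $g$, then $Gg\le\kappa\, Gf$ everywhere.
\end{proposition}

\begin{proof}
Fix $a\in V$. Let $u=Gf$, which is positive on the support of $g$. Let $\nu=\sum_bf(b)\nu_{ab}$ and $X=\sum_zg(z)Y_z/u(z)$. By \eqref{eq:first}, $\nu[1]=u(a)$ and $\nu[X]=Gg(a)$. By \eqref{eq:second} and the hypothesis,
\begin{equation}
\nu[X^2]\le\kappa\sum_zG(a,z)\frac{g(z)}{u(z)}\sum_wG(z,w)g(w)\le\kappa\,Gg(a).
\end{equation}
The claim now follows from $\nu[X]^2\le\nu[1]\,\nu[X^2]$.
\end{proof}

The classical domination principle for Green functions is the same statement with $\kappa$ replaced by $1$. We will apply Proposition~\ref{prop:max} to subcritical two-point functions of the following type.

\begin{assumption}
\label{ass:G}
For $\beta\in(0,\beta_c)$, the function $G_\beta:\Gamma\to(0,1]$ obeys $G_\beta(o)=1$, $G_\beta(x\inv)=G_\beta(x)$, and
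\begin{equation}
\label{eq:super}
G_\beta(xy)\ge G_\beta(x)G_\beta(y)\qquad(x,y\in\Gamma).
\end{equation}
It is nondecreasing in $\beta$, with pointwise limit $G_c$ as $\beta\uparrow\beta_c$. In addition:
\begin{enumerate}[label=(\roman*)]
\item $\chi(\beta)=\sum_xG_\beta(x)$ is finite for each $\beta<\beta_c$;
\item each $G_\beta$ has local times with the same constant $K$;
\item $G_c(x)\to\rho$ as $x\to\infty$, where $\rho=\inf_xG_c(x)\ge0$.
\end{enumerate}
\end{assumption}

Condition (iii) allows $\rho>0$, so we do not assume that the phase transition is continuous. In applications, (iii) holds because there is at most one infinite cluster at the critical point. Section~\ref{sec:pf-decay} is devoted to the proof of the next theorem.

\begin{theorem}[Decay]
\label{thm:decay}
Let $q>1$ and $K\ge0$. There is a finite $d_0(q,K)$ such that the following statements hold under Assumption~\ref{ass:G}.
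\begin{enumerate}[label=(\roman*)]
\item If $\dim\Gamma>d_0(q,K)$, then $G_c\in\ell^q(\Gamma)$. For $\Gamma=\Z^d$ and $q\le2$, it suffices that $d>C_K/(q-1)$, where $C_K$ depends only on $K$.
\item If $\Gamma$ is nonamenable and $\chi(\beta)\to\infty$ as $\beta\uparrow\beta_c$, then $\norm{G_\beta}_{2\to2}/\chi(\beta)\to0$.
\end{enumerate}
\end{theorem}

The function $|x|^{-(d-2)}$ is in $\ell^q$ at infinity exactly when $d>2q/(q-1)$, so the condition for $\Z^d$ has the optimal form. With $q=1+2C_K/d$ and H\"older's inequality, it gives
\begin{equation}
\sum_{|x|\le r}G_c(x)=O(r^{2C_K})
\end{equation}
for all large $d$. Thus, on average, the decay exponent is at least the Gaussian value $d-2$ minus a constant which depends neither on $d$ nor on $S$.

\subsection{Application to statistical mechanical models}

In Bernoulli bond percolation, the edges of a graph are independently open or closed, and $\tau(x,y)$ is the probability that $x$ and $y$ are joined by an open path. The following theorem, which is proved in Section~\ref{sec:pf-LT}, has no hypothesis of symmetry or subcriticality.

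\begin{theorem}[Local times]
\label{thm:LT}
For Bernoulli bond percolation on any countable graph, with arbitrary edge probabilities, $\tau$ has local times with constant $16$. In particular, $\tau$ obeys the maximum principle with $\kappa=18$.
\end{theorem}

On the Cayley graph of $(\Gamma,S)$, let $\tau_p(x)$ be the probability that $x$ lies in the cluster $\Ccal$ of $o$ when each edge is open with probability $p$, and let $p_c$ be the critical value. Let $\langle\cdot\rangle_\beta$ be the free state of the Ising model on the same graph, at inverse temperature $\beta$ and zero field, and let $\beta_c$ be its critical value. We have $p_c<1$ and $\beta_c<\infty$ whenever $\dim\Gamma>1$ \cite{DGRSY20}. Our main result is as follows.

\begin{theorem}[Mean-field behaviour]
\label{thm:main}
There is an absolute constant $d_0$ such that, on every Cayley graph with $\dim\Gamma>d_0$, the triangle and bubble conditions hold:
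\begin{equation}
\label{eq:triangle}
\sum_{x,y\in\Gamma}\tau_{p_c}(o,x)\tau_{p_c}(x,y)\tau_{p_c}(y,o)<\infty,
\qquad
\sum_{x\in\Gamma}\langle\sigma_o\sigma_x\rangle_{\beta_c}^2<\infty.
\end{equation}
Consequently, up to constant factors which may depend on the graph, as $\eps\downarrow0$ and $n\to\infty$,
\begin{equation}
\label{eq:exponents}
\E_{p_c-\eps}|\Ccal|\asymp\eps\inv,\qquad
\P_{p_c}(|\Ccal|\ge n)\asymp n^{-1/2},\qquad
\P_{p_c+\eps}(|\Ccal|=\infty)\asymp\eps.
\end{equation}
If $\dim\Gamma=\infty$, then both critical two-point functions are in $\ell^q(\Gamma)$ for every $q>1$.
\end{theorem}

\begin{proof}
We first verify Assumption~\ref{ass:G} for $\tau_p$, with $p$ in the role of $\beta$. The bound \eqref{eq:super} is the Harris inequality, and $G_c=\tau_{p_c}$ by left-continuity. Condition (i) is the sharpness of the phase transition, which is proved for both models on all transitive graphs in \cite{DT16}. Condition (ii) is Theorem~\ref{thm:LT}. For (iii), there is at most one infinite cluster at $p_c$. Indeed, this follows from the Burton--Keane theorem if $\Gamma$ is amenable (see \cite[Chapter~7]{LP16}), and there is no infinite cluster if $\Gamma$ is nonamenable \cite{BLPS99}. With $\theta=\P_{p_c}(|\Ccal|=\infty)$, the Harris inequality therefore gives
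\begin{equation}
\label{eq:theta}
\theta^2\le\tau_{p_c}(x)\le\P_{p_c}(x\in\Ccal,\,|\Ccal|<\infty)+\P_{p_c}(o\leftrightarrow\infty,\,x\leftrightarrow\infty).
\end{equation}
The right-hand side tends to $\theta^2$ as $x\to\infty$, by mixing.

For the Ising model, \eqref{eq:super} and monotonicity are Griffiths' inequalities, and the free state is left-continuous. On a finite graph, take independent random currents with sources $\{a\}\triangle\{b\}$ and $\varnothing$, and let $Y_z$ be the indicator that $z$ is connected to $a$ in their sum. Let $\nu_{ab}$ be the law of $Y$ multiplied by $\langle\sigma_a\sigma_b\rangle$. Then \eqref{eq:first} is the switching lemma, and \eqref{eq:second} with $K=0$ is \cite[Proposition~A.3]{AD21}, whose proof is valid on any finite graph. A subsequential weak limit gives (ii). Finally, $\langle\sigma_o\sigma_x\rangle_{\beta_c}$ is a connection probability for the free random-cluster measure, which is insertion tolerant, positively associated, and mixing. In the nonamenable case it has no infinite cluster \cite{HJL02,Hutc23}. So \eqref{eq:theta} applies again and gives (iii).

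Theorem~\ref{thm:decay} now gives the last claim, and shows that both critical two-point functions are in $\ell^{3/2}(\Gamma)$ when $\dim\Gamma>d_0=d_0(\frac32,16)$. This implies \eqref{eq:triangle}, since the triangle diagram is at most $\norm{\tau_{p_c}}_{3/2}^3$ by Young's inequality. The triangle condition implies \eqref{eq:exponents} on every unimodular transitive graph, and in particular on every Cayley graph \cite{AN84,BA91,Scho01,Hutc22}.
\end{proof}

\begin{corollary}
\label{cor:nonunique}
On every Cayley graph of a nonamenable group, there is a $p>p_c$ for which $\norm{\tau_p}_{2\to2}<\infty$. For this $p$ there are infinitely many infinite clusters.
\end{corollary}

\begin{proof}
Let $p=p_c+\eps$ and $r=p_c-\eps$. We obtain $p$-percolation from $r$-percolation by adding edges independently with probability $s=2\eps/(1-r)$. By decomposing a self-avoiding open path at its added edges and using the BK inequality, we get
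\begin{equation}
\norm{\tau_p}_{2\to2}\le\sum_{n\ge0}(s|S|)^n\norm{\tau_r}_{2\to2}^{n+1}.
\end{equation}
Nonamenable groups have $\dim\Gamma=\infty$, so \eqref{eq:exponents} and Theorem~\ref{thm:decay}(ii) give $\norm{\tau_r}_{2\to2}=o(\eps\inv)$. The series therefore converges for small $\eps$. Then $\tau_p\in\ell^2(\Gamma)$, whereas uniqueness of the infinite cluster would imply $\inf_x\tau_p(x)>0$. Since the number of infinite clusters is $0$, $1$ or $\infty$, it must be $\infty$.
\end{proof}

This way of deducing nonuniqueness from an operator bound is due to Hutchcroft \cite{Hutc19}. Nonuniqueness, and the absence of percolation at $p_c$ which is contained in \eqref{eq:exponents}, were conjectured by Benjamini and Schramm \cite{BS96}. The latter was proved for exponential growth in \cite{Hutc16}. For $\Z^d$ it was reduced in \cite{KN24} to a connection inequality, which is similar in spirit to our maximum principle, and a proof for $\Z^3$ has recently appeared \cite{OAI26}. Work on these two conjectures is advancing quickly, and we make no claim of priority for them. Our focus is on the quantitative statements \eqref{eq:triangle}--\eqref{eq:exponents}.

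\section{Proof of decay Theorem~\ref{thm:decay}}
\label{sec:pf-decay}

\subsection{Outline of proof}

Suppose that $G_c\notin\ell^q$. We bound $\dim\Gamma$ in three steps, and it is essential that the resulting constants depend only on $q$ and $K$.

\medskip\noindent
{\bf A structured level set.}
Let $A=\{G_\beta\ge\lambda\}$. The maximum principle says that if all points of $A$ are well connected to $o$, then they must be well connected to each other. For a suitable $\lambda$, this makes $A$ comparable to an approximate group. A positive fraction of $A$ then lies in a coset of a subgroup $H$ of bounded growth dimension.

\medskip\noindent
{\bf Flatness of potentials.}
We must exclude the possibility that $H$ is a small part of $\Gamma$, such as a plane in $\Z^d$. By \eqref{eq:super}, a potential $G_\beta f$ decreases by at most a constant factor in each step, but this factor depends on the model and accumulates with distance. We prove that if $f$ is diffuse, then there are arbitrarily large balls on which the total loss is bounded in terms of $K$ alone. The reason is a law of large numbers for local times, averaged over many scales.

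\medskip\noindent
{\bf Bounded index.}
Flatness forces many cosets of $H$ to carry a definite fraction of the mass of $G_\beta$ on a slightly larger level set. This bounds the index of $H$, so $\dim\Gamma=\dim H$.

\subsection{Reduction to flatness of potentials}

Assumption~\ref{ass:G} is in force for the rest of Section~\ref{sec:pf-decay}, and we write $G=G_\beta$ with $\beta<\beta_c$. Let $\E$ be expectation for the probability measure $\chi(\beta)\inv\sum_b\nu_{ob}$. Summation of \eqref{eq:first}--\eqref{eq:second} over $b$, with the Cauchy--Schwarz inequality for the last term, gives
\begin{equation}
\label{eq:moments}
\E Y_z=G(z),\qquad
\E[Y_zY_w]\le G(z,w)\Big(G(z)+G(w)+K\sqrt{G(z)G(w)}\Big).
\end{equation}
For finitely supported $f\ge0$, the variable $Y(f)=\sum_zf(z)Y_z$ therefore obeys
\begin{equation}
\label{eq:Yf}
\E Y(f)=Gf(o),\qquad
\E [Y(f)^2]\le\kappa\sum_{z,w}G(z)f(z)G(z,w)f(w)\le\kappa\norm{Gf}_\infty^2.
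\end{equation}
Let $\Pcal_\delta=\Pcal_\delta(\beta)$ be the set of finitely supported $f\ge0$ with $\norm f_\infty\le\delta$ and $\norm{Gf}_\infty\le1$.

\begin{proposition}[Flatness]
\label{prop:flat}
Let $Z\subset\Gamma$ be finite and let $t,\eps>0$. There is a $\delta>0$ such that, for all $\beta$ sufficiently close to $\beta_c$ and all $f\in\Pcal_\delta$, the potential $u=Gf$ satisfies
\begin{equation}
\label{eq:flat}
\Big|\Big\{x\in\Gamma:\ u(x)\ge3t,\ \min_{z\in Z}u(xz)<\frac{t}{2\kappa}\Big\}\Big|\le\eps\norm u_2^2.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:decay}(i) assuming Proposition~\ref{prop:flat}]
We may assume that $q\le2$. Let $\alpha=(q-1)/2\in(0,\frac12]$, and let
\begin{equation}
m(r)=\sum_{x:\,G(x)\ge r}G(x)\qquad(r>0).
\end{equation}
Since $m(r)\le\chi(\beta)$, the function $r^\alpha m(r)$ attains its maximum at some $\lambda=\lambda(\beta)\in(0,1]$. We set $A=\{G\ge\lambda\}$, $m=m(\lambda)$, and $N=m/\lambda$. Then $A=A\inv$ and
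\begin{equation}
\label{eq:level}
|A|\le N,\qquad m(r\lambda)\le r^{-\alpha}m\quad(r>0),\qquad \norm{G\1_A}_\infty\le m.
\end{equation}
The last inequality holds because $A$ maximises the sum of $G$ among sets of cardinality $|A|$.

Suppose that $G_c\notin\ell^q(\Gamma)$. Since
\begin{equation}
\sum_xG(x)^q=2\alpha\int_0^1r^{2\alpha-1}m(r)\,dr\le2\lambda^\alpha m\le 2m,
\end{equation}
monotone convergence shows that $m\to\infty$ as $\beta\uparrow\beta_c$. The constants $R,L,c,t,s$ below depend only on $q$ and $K$.

\medskip\noindent\emph{Step 1: Construction of the subgroup.}
By \eqref{eq:Yf} with $f=\1_A$,
\begin{equation}
m^2\le\sum_{z,w\in A}\kappa\,G(z)G(z,w).
\end{equation}
Let $R=(8\kappa)^{1/\alpha}$, so that $m(R\lambda)\le m/(8\kappa)$. By \eqref{eq:level}, the terms with $G(z)\ge R\lambda$ contribute at most $m^2/8$, and so do the terms with $G(z,w)\ge R\lambda$. The terms with $G(z,w)<\lambda/(4\kappa)$ contribute at most $m\lambda|A|/4\le m^2/4$. Each remaining term is at most $\kappa R^2\lambda^2$, so there are at least $N^2/(2\kappa R^2)$ of them. With $A'=\{G\ge\lambda/(4\kappa)\}$, this and \eqref{eq:level} give
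\begin{equation}
\sum_{x\in A'}(\1_A*\1_A)(x)\ge\frac{N^2}{2\kappa R^2},\qquad |A'|\le16\kappa^2N,
\end{equation}
where $(\1_A*\1_A)(x)$ is the number of ways to write $x$ as a product of two elements of $A$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:energy}
|A|^3\ge\norm{\1_A*\1_A}_2^2\ge\frac{N^3}{L}\ge\frac{|A|^3}{L},\qquad L=64\kappa^4R^4.
\end{equation}
Lemma~\ref{lem:structure} now provides a finitely generated subgroup $H$ with $\dim H\le C(L)$, and an element $y_0$, such that
\begin{equation}
B=A\cap y_0H\quad\text{satisfies}\quad|B|\ge cN,\qquad c=C(L)\inv L^{-1/3}.
\end{equation}
If $\Gamma=\Z^d$, then we can take $\dim H\le C_*\log L\le C_K/(q-1)$. It remains to prove that $H$ has finite index when $\beta$ is close to $\beta_c$.

\medskip\noindent\emph{Step 2: Application of flatness.}
Let $f=\1_B/m$ and $u=Gf$. Then $u\le1$ by \eqref{eq:level}, and $\norm f_\infty\to0$ as $\beta\uparrow\beta_c$. By \eqref{eq:Yf} applied to the function $\1_B/G$,
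\begin{equation}
|B|^2\le\frac\kappa\lambda\sum_{z,w\in B}G(z,w)=\kappa N\sum_{z\in B}u(z).
\end{equation}
So the average of $u$ over $B$ is at least $6t$, where $t=c/(6\kappa)$. Since $u\le1$, it follows that
\begin{equation}
\label{eq:many}
|\{u\ge3t\}|\ge3t|B|\ge3tcN.
\end{equation}
To bound $\norm u_2$, we split $G$ into its restrictions to $A$ and to the complement of $A$. The first has $\ell^1$ norm $m$. For the second, \eqref{eq:level} gives $\sum_{x\notin A}G(x)^2\le\int_0^\lambda m(r)\,dr\le2\lambda m$. By Young's inequality,
\begin{equation}
\label{eq:u2}
\norm u_2\le|B|^{1/2}+m\inv|B|(2\lambda m)^{1/2}\le3N^{1/2}.
\end{equation}
Let $s=t/(4\kappa)$ and fix an integer $n\ge s^{-2}$. We apply Proposition~\ref{prop:flat} with $Z=\Lambda_n$ and $\eps=tc/4$. By \eqref{eq:many}--\eqref{eq:u2}, if $\beta$ is close enough to $\beta_c$ then there is an $x$ such that $u\ge2s$ on $x\Lambda_n$.

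\medskip\noindent\emph{Step 3: Bound on the index.}
For $y\in x\Lambda_n$, we have $\sum_{w\in y\inv B}G(w)=mu(y)\ge2sm$. The terms with $G(w)<s\lambda$ contribute at most $s\lambda|B|\le sm$. Since $y\inv B\subset y\inv y_0H$,
\begin{equation}
\sum_{w\in y\inv y_0H}G(w)\1_{G(w)\ge s\lambda}\ge sm.
\end{equation}
Distinct cosets are disjoint, and $m(s\lambda)\le s\inv m$. There are therefore at most $s^{-2}\le n$ distinct cosets among $zx\inv y_0H$ with $z\in\Lambda_n$. These cosets form a ball of radius $n$ in the connected Schreier graph on $\Gamma/H$. If $H$ had infinite index, the ball would have at least $n+1$ elements. Hence $H$ has finite index, and $\dim\Gamma=\dim H$ obeys the bounds found in Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}(ii) assuming Proposition~\ref{prop:flat}]
Suppose that $\norm G_{2\to2}\ge c\chi$ for some $c>0$, along a sequence $\beta\uparrow\beta_c$. The kernel $P=G/\chi$ is symmetric and stochastic. Cheeger's inequality \cite[Theorem~6.7]{LP16} gives
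\begin{equation}
\sup_{0<|B|<\infty}\frac1{|B|}\sum_{z,w\in B}P(z,w)\ge1-\sqrt{1-\norm P_{2\to2}^2}\ge\frac{c^2}2.
\end{equation}
Let $t=c^2/18$, and choose a finite $B$ such that $u=P\1_B$ has average at least $6t$ over $B$. We have $u\le1$, $|\{u\ge3t\}|\ge3t|B|$, and $\norm u_2^2\le\norm u_1=|B|$. Given $n$, we apply Proposition~\ref{prop:flat} with $f=\1_B/\chi$, $Z=\Lambda_n$ and $\eps=t$. For $\beta$ close to $\beta_c$, it yields a set $B'$ with $|B'|\ge2t|B|$ and $u\ge t/(2\kappa)$ on $B'\Lambda_n$. Thus
\begin{equation}
|B'\Lambda_n|\le2\kappa t\inv|B|\le\kappa t^{-2}|B'|.
\end{equation}
Nonamenability gives $|B'\Lambda_n|\ge(1+h)^n|B'|$ for a fixed $h>0$, and this is a contradiction for large $n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}

Recall that $\rho$ is the limit of $G_c$ at infinity. For the main case $\rho=0$, we use the following lemma.

\begin{lemma}
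\label{lem:LLN}
Suppose that $\rho=0$ and $\sum_xG_c(x)=\infty$. Let $Z\subset\Gamma$ be finite and let $\eta>0$. There are a $\delta>0$ and a finitely supported $g\ge0$, with $\norm{G_cg}_\infty=G_cg(o)=1$, such that for all $\beta$ sufficiently close to $\beta_c$,
\begin{alignat}{2}
\label{eq:hit}
Gg(z)&\ge\tfrac34&&(z\in Z),\\
\label{eq:submean}
Gf(x)&\le\sum_w\mu(w)\,Gf(xw)+\eta\qquad&&(x\in\Gamma,\ f\in\Pcal_\delta).
\end{alignat}
Here $\mu$ is the probability measure $\mu(w)=g(w)G_c(w)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:flat} assuming Lemma~\ref{lem:LLN}]
We call $x$ \emph{bad} if it belongs to the set in \eqref{eq:flat}. If $G_c$ is summable, then $u<3t$ everywhere when $\delta$ is small, and there are no bad points. So we assume that $G_c$ is not summable.

\medskip\noindent\emph{Case 1: $\rho=0$.}
Let $\gamma=\frac12\min_ZG_c$, and take $\beta$ so close to $\beta_c$ that $G\ge\gamma$ on $Z$. We apply Lemma~\ref{lem:LLN} with $\eta=\min\{t,\eps\gamma t^3/8\}$. For $x\in\Gamma$, let $W_x=\{w:u(xw)<t\}$.

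We claim that $\mu(W_x)>\gamma/4$ if $x$ is bad. Suppose instead that $\mu(W_x)\le\gamma/4$, and let $g'$ be the restriction of $g$ to the complement of $W_x$. Since $Gg'\le1$, we have $t\,Gg'\le u(x\,\cdot)$ on the support of $g'$. The function $u(x\,\cdot)$ is the potential of $f(x\,\cdot)$, so Proposition~\ref{prop:max} gives $u(xz)\ge t\kappa\inv Gg'(z)$ for all $z$. For $z\in Z$, \eqref{eq:super} gives $G(z,w)\le\gamma\inv G(w)$, and hence by \eqref{eq:hit},
\begin{equation}
Gg'(z)\ge\tfrac34-\gamma\inv\mu(W_x)\ge\tfrac12.
\end{equation}
Thus $x$ is not bad, which proves the claim.

Let $h=(u-t)_+$, which has finite support, and let $\bar h(x)$ and $v(x)$ be the mean and variance of $h(xw)$ when $w$ has law $\mu$. By \eqref{eq:submean}, $\bar h\ge(h-\eta)_+$. Since right translations preserve counting measure,
\begin{equation}
\sum_xv(x)=\sum_x\big(h(x)^2-\bar h(x)^2\big)\le2\eta\sum_xh(x)\le\frac{2\eta}t\norm u_2^2.
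\end{equation}
If $x$ is bad, then $\bar h(x)\ge2t-\eta\ge t$, while $h(xw)=0$ for $w\in W_x$. So $v(x)\ge\gamma t^2/4$ by the claim. The number of bad points is therefore at most $8\eta\gamma\inv t^{-3}\norm u_2^2\le\eps\norm u_2^2$.

\medskip\noindent\emph{Case 2: $\rho>0$.}
Since $G_c\to\rho$, we can choose $n$ so that the sum of $G_c$ over any $n$ points is at most $2\rho n$. Fix a finite set $W$ with $|W|\ge n/(\eps t^2\rho^2)$. Since $G_c\ge\rho$, we have $G\ge\rho/2$ on $W\cup Z\inv WW\inv$ when $\beta$ is close to $\beta_c$.

Suppose that $xWW\inv$ contains a set $T$ of $n$ points on which $u\ge3t$. Then $G\1_T\le2\rho n$ everywhere, and $G\1_T\ge\rho n/2$ on $xZ$. Proposition~\ref{prop:max} with $g=\frac{3t}{2\rho n}\1_T$ gives $u\ge3t/(4\kappa)$ on $xZ$, so $x$ is not bad.

Thus, if $x$ is bad, then $xWW\inv$ contains fewer than $n$ bad points. It follows that each element of $\Gamma$ lies in fewer than $n$ of the sets $xW$ with $x$ bad. On each such set, \eqref{eq:super} gives $u(xw)\ge G(w)u(x)\ge t\rho$. The number of bad points is therefore at most $n\norm u_2^2/(|W|t^2\rho^2)\le\eps\norm u_2^2$.
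\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LLN}]
We begin with an estimate for separated scales. Given a finitely supported $g_0\ge0$ and $\eta_0>0$, there is a $\delta_0>0$, independent of $\beta$, such that
\begin{equation}
\label{eq:separated}
\E[Y(g_0)Y(f)]\le\sum_zg_0(z)G(z)\,Gf(z)+\eta_0\qquad(f\in\Pcal_{\delta_0}).
\end{equation}
Indeed, by \eqref{eq:moments}, for any $r>0$ the left-hand side exceeds the sum on the right by at most
\begin{equation}
(1+K)\sum_{z,w}g_0(z)G(z,w)f(w)\sqrt{G_c(w)}\le(1+K)\norm{g_0}_1\big(\sqrt r+\delta_0|\{G_c>r\}|\big).
\end{equation}
The set $\{G_c>r\}$ is finite because $\rho=0$, so it suffices to choose first $r$ and then $\delta_0$ small.

Let $\gamma=\frac12\min_ZG_c$. By decreasing $\eta$, we may assume that $\eta\le\gamma/4$. Let $\zeta=\eta/(1+2\sqrt\kappa)$, and fix an integer $n\ge\kappa\zeta^{-2}$. For $1\ge\lambda_1>\cdots>\lambda_n>0$, define
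\begin{equation}
A_j=\{G_c\ge\lambda_j\},\qquad f_j=\frac{\1_{A_j}}{\sum_{x\in A_j}G_c(x)},\qquad g=\frac1n\sum_{j=1}^nf_j.
\end{equation}
As in \eqref{eq:level}, $\norm{G_cf_j}_\infty=G_cf_j(o)=1$, and so the same holds for $g$. Since $G_c$ is not summable, $\norm{f_j}_\infty\to0$ as $\lambda_j\to0$. Also, $\norm g_\infty\le\norm{f_1}_\infty$. By \eqref{eq:separated}, we can therefore choose $\lambda_1$ so small that, for all $\beta<\beta_c$,
\begin{equation}
\label{eq:zg}
\E[Y_zY(g)]\le G(z)\,Gg(z)+\zeta\qquad(z\in Z).
\end{equation}
Again by \eqref{eq:separated}, we can then choose $\lambda_2,\ldots,\lambda_n$ in turn so that $\E[Y(f_i)Y(f_j)]\le1+\zeta^2$ for all $i<j$ and all $\beta<\beta_c$. With \eqref{eq:Yf} for the diagonal terms, this gives $\E[Y(g)^2]\le1+2\zeta^2$.

Now $g$ is fixed. For $\beta$ close to $\beta_c$, we have $G\ge\gamma$ on $Z$ and $\E Y(g)=Gg(o)\ge1-\zeta^2$, so that
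\begin{equation}
\E[(Y(g)-1)^2]\le4\zeta^2.
\end{equation}
By \eqref{eq:Yf} and the Cauchy--Schwarz inequality, every $f\in\Pcal_1$ then satisfies
\begin{equation}
\label{eq:insert}
Gf(o)=\E Y(f)\le\E[Y(g)Y(f)]+2\sqrt\kappa\,\zeta.
\end{equation}
For $f=\1_{\{z\}}$ with $z\in Z$, \eqref{eq:zg} and \eqref{eq:insert} give $G(z)\le G(z)\,Gg(z)+\eta$. This proves \eqref{eq:hit}, since $\eta\le G(z)/4$. Finally, let $\delta$ be the value of $\delta_0$ in \eqref{eq:separated} for $g_0=g$ and $\eta_0=\zeta$. Then \eqref{eq:insert} gives \eqref{eq:submean} for $x=o$, and the general case follows because $\Pcal_\delta$ is invariant under left translation.
\end{proof}

\section{Proof of local time Theorem~\ref{thm:LT}}
\label{sec:pf-LT}

It suffices to construct local times with values in $[0,2]$ on a finite graph $(V,E)$. Indeed, along an exhaustion of a countable graph by finite subgraphs, the two-point functions converge. By compactness of $[0,2]^V$ the measures $\nu_{ab}$ have a subsequential weak limit, and \eqref{eq:first}--\eqref{eq:second} pass to this limit.

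We fix $a\in V$, write $\Ccal$ for its cluster, and fix an ordering of $E$. A set of vertices is \emph{connected in} $U\subset E$ if it lies in a single cluster of the open edges of $U$. For $X\subset V$, let $\tau(X)$ be the probability that $X$ is connected in $E$; we write $\tau(x,y,z)$ for $\tau(\{x,y,z\})$. In this section, $\P$ and $\E$ refer to the percolation configuration together with an independent sequence of fair coins.

\subsection{Construction of the local times}

We explore $\Ccal$ by a randomised depth-first search. Its state at time $t$ consists of a set $U_t$ of unexamined edges and a stack of vertices, in which repetitions are allowed. Initially $U_0=E$ and the stack has the single entry $a$. The state is frozen once the stack is empty. Otherwise, let $v$ be the top entry. Step $t$ is as follows.
\begin{itemize}
\item If no edge of $U_t$ contains $v$, we delete the top entry and set $U_{t+1}=U_t$.
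\item Otherwise, we examine the first such edge $e_t=\{v,v'\}$ and set $U_{t+1}=U_t\setminus\{e_t\}$. If $e_t$ is closed, the stack is unchanged. If $e_t$ is open, we replace the top entry by the two entries $v$ and $v'$, in an order decided by the $t$-th coin.
\end{itemize}
Let $\Fcal_t$ be generated by the outcomes of the steps before step $t$. Then $U_{t+1}$ is $\Fcal_t$-measurable, and given $\Fcal_t$ the edges of $U_t$ have their original product law. The same holds at stopping times. The stack empties in finite time, and by then the examined edges are exactly those with an endpoint in $\Ccal$. Since only the top entry is ever used, the search is recursive:
\begin{itemize}
\item[(R)] If $v$ is the top entry at time $t$, then from time $t$ until the stack first becomes shorter than it was at time $t$, the process is a complete search of the graph $(V,U_t)$ started from $v$.
\end{itemize}

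For $I\subset V$, we define the martingale
\begin{equation}
M_t^I=\P(I\subset\Ccal\mid\Fcal_t),
\end{equation}
and we write $M_t^z$ when $I=\{z\}$. Let $D_t$ be the set of vertices which have been on the stack by time $t$. Then $z\in\Ccal$ if and only if $z$ is connected in $U_t$ to a vertex of $D_t$ (possibly to itself). Consequently, for any stopping time $r$, on the event $t\le r<\infty$ the inclusion $U_r\subset U_t$ gives
\begin{equation}
\label{eq:old}
\P(z\text{ is connected in }U_r\text{ to a vertex of }D_t\mid\Fcal_r)\le M_t^z.
\end{equation}

For $X\subset V$ with $|X|\ge2$, the \emph{separation time} $T_X$ is the value of $t$ for which $X$ is connected in $U_t$ but not in $U_{t+1}$. Such a time exists if and only if $X\subset\Ccal$. It is not a stopping time. The next identity is the basis of our construction.

\begin{lemma}
\label{lem:product}
If $|X|\ge2$ and $\varnothing\ne I\subset X$, then
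\begin{equation}
\label{eq:product}
\E\big[M^I_{T_X};\,X\subset\Ccal\big]=\tau(I\cup\{a\})\,\tau(X).
\end{equation}
This remains true if the coins are replaced by the rule that $v'$ always goes on top.
\end{lemma}

\begin{proof}
For $U\subset E$, let $\phi(U)$ be the probability that $X$ is connected in $U$. Then $\P(T_X=t\mid\Fcal_t)=\phi(U_t)-\phi(U_{t+1})$. This quantity is $\Fcal_t$-measurable, so the left-hand side of \eqref{eq:product} equals
\begin{equation}
\sum_{t\ge0}\E\big[M_t^I\,(\phi(U_t)-\phi(U_{t+1}))\big]=\E\big[\1_{I\subset\Ccal}\,(\phi(E)-\phi(U_\infty))\big].
\end{equation}
If $I\subset\Ccal$, then some vertex of $X$ lies in no edge of $U_\infty$, so $\phi(U_\infty)=0$. Since $\phi(E)=\tau(X)$, the result follows.
\end{proof}

On the event $T_X=t$, the edge $e_t$ is open, and its removal splits the cluster of $X$ in $U_t$ into two \emph{sides}, each containing one endpoint of $e_t$. For $b\in X$, let $\Acal(X,b)$ be the event that $X\subset\Ccal$ and that the endpoint on the side of $b$ is placed \emph{below} the other endpoint. The event $\{T_X=t\}$, the two sides, and $M_t^I$ are all determined by the percolation configuration and the coins used before step $t$. Since the $t$-th coin is fair,
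\begin{equation}
\label{eq:half}
\E\big[M^I_{T_X};\,\Acal(X,b)\big]=\tfrac12\,\tau(I\cup\{a\})\,\tau(X).
\end{equation}

For $z\ne b$, we write $T_{zb}=T_{\{z,b\}}$ and $\Acal_{zb}=\Acal(\{z,b\},b)$. On $\Acal_{zb}$, the side of $z$ is searched before the side of $b$. We now fix $b$ and define
\begin{equation}
\label{eq:Ydef}
Y_z=2M^z_{T_{zb}}\1_{\Acal_{zb}}\quad(z\ne b),\qquad Y_b=\1_{b\in\Ccal}.
\end{equation}
These variables take values in $[0,2]$ and vanish unless $b\in\Ccal$. Let $\nu_{ab}=\P(Y\in\cdot\,,\ b\in\Ccal)$. Then \eqref{eq:first} holds by \eqref{eq:half}.

\subsection{The second moment}

\begin{lemma}
\label{lem:second}
For all $z,w\in V$,
\begin{equation}
\label{eq:YY}
\E[Y_zY_w]\le\tau(a,z)\tau(z,w)\tau(w,b)+\tau(a,w)\tau(w,z)\tau(z,b)+2\,\tau(a,z,w)\tau(z,w,b).
\end{equation}
\end{lemma}

The three-point functions are controlled by an inequality of Gladkov \cite{Glad24}. For completeness, we include a version of his depth-first argument, phrased in terms of Lemma~\ref{lem:product}.

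\begin{lemma}[Gladkov]
\label{lem:gladkov}
For all $a,z,b\in V$, we have $\tau(a,z,b)^2\le8\,\tau(a,z)\tau(z,b)\tau(a,b)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:LT} assuming Lemmas~\ref{lem:second}--\ref{lem:gladkov}]
We have already verified \eqref{eq:first}. By Lemma~\ref{lem:gladkov}, the last term of \eqref{eq:YY} is at most
\begin{equation}
16\,\tau(z,w)\sqrt{\tau(a,z)\tau(w,b)\,\tau(a,w)\tau(z,b)},
\end{equation}
so \eqref{eq:second} holds with $K=16$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
If $z=b$, then $\E[Y_zY_w]=\E Y_w=\tau(a,w)\tau(w,b)$, which is the second term on the right-hand side of \eqref{eq:YY}. The case $w=b$ is symmetric. So we assume that $z,w\ne b$.

Let $X=\{z,w,b\}$, $T=T_X$, and $\Acal=\Acal(X,b)$. If $Y_zY_w>0$, then $X\subset\Ccal$, $T=\min\{T_{zb},T_{wb}\}$, and $\Acal$ occurs. We will show that
\begin{equation}
\label{eq:decomp}
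Y_zY_w\le4M_T^zM_T^w\1_\Acal+R_{zw}+R_{wz},
\end{equation}
for nonnegative variables with $\E R_{zw}\le\tau(a,z)\tau(z,w)\tau(w,b)$, and similarly for $R_{wz}$. This suffices. Indeed, the Harris inequality for the edges of $U_t$ gives $M_t^zM_t^w\le M_t^{\{z,w\}}$ for every $t$. By \eqref{eq:half}, the first term on the right-hand side of \eqref{eq:decomp} therefore has expectation at most $2\tau(a,z,w)\tau(z,w,b)$.

When $T_{zb}=T_{wb}$, the first term alone bounds $Y_zY_w$. In particular, we can take $R_{zz}=0$. By symmetry, it remains to consider $z\ne w$ and the event $T_{zb}<T_{wb}$.

\medskip\noindent\emph{Restarting the search.}
Fix $t$, and suppose that step $t$ examines an open edge. Let $x$ be the top entry at time $t+1$, and let $y$ be the entry below it, so that $e_t=\{x,y\}$. Let $\Ccal'$ be the cluster of $x$ in $U_{t+1}$, and let $s$ be the stopping time at which this entry $y$ reaches the top. By (R), $U_s$ is obtained from $U_{t+1}$ by removing the edges with an endpoint in $\Ccal'$. The event
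\begin{equation}
\Ecal_t=\{\text{step $t$ examines an open edge},\ z\in\Ccal',\ y\notin\Ccal'\}
\end{equation}
is $\Fcal_s$-measurable, and on this event $y$ has the same cluster in $U_s$ as in $U_{t+1}$. It follows from the definitions that
\begin{align}
\label{eq:event1}
\{T_{zb}=t<T_{wb}\}\cap\Acal_{zb}&=\Ecal_t\cap\{y,w,b\text{ are connected in }U_s\},\\
\label{eq:event2}
\{T_{zw}=t\}\cap\Acal_{zw}&=\Ecal_t\cap\{y,w\text{ are connected in }U_s\},
\end{align}
where the left-hand side of \eqref{eq:event1} includes the requirement that $T_{wb}$ exists.

By (R) again, a search of $(V,U_s)$ from $y$ begins at time $s$. For times $r$ during this search, let $\tilde M_r^w$ be the conditional probability, given $\Fcal_r$, that $y,w$ are connected in $U_s$. Let $\tilde Y_w^{(t)}$ be the local time \eqref{eq:Ydef} for this search, with the same $b$. Since $\tau(w,b)$ can only decrease when edges are removed, \eqref{eq:half} gives
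\begin{equation}
\label{eq:restart}
\E[\tilde Y_w^{(t)}\mid\Fcal_s]\le\P(y,w\text{ are connected in }U_s\mid\Fcal_s)\,\tau(w,b).
\end{equation}

\medskip\noindent\emph{Comparison of the martingales.}
On the $\Fcal_s$-measurable event $\Ecal_t\cap\{w\notin\Ccal'\}$, we claim that
\begin{equation}
\label{eq:compare}
M_r^w\le M_t^w+\tilde M_r^w
\end{equation}
for all $r$ during the search from $y$. To see this, suppose that $w\in\Ccal$ but that $w$ is not connected to $y$ in $U_s$. Then the cluster of $w$ in $U_{t+1}$ contains neither $x$ nor $y$, so it is also the cluster of $w$ in $U_t$. This cluster meets $D_t$. Apart from $e_t$, all open edges examined between times $t$ and $r$ belong to the clusters of $x$ and $y$ in $U_{t+1}$. Hence $w$ is connected in $U_r$ to a vertex of $D_t$, and \eqref{eq:compare} follows from \eqref{eq:old}.

\medskip\noindent\emph{Conclusion.}
On the event \eqref{eq:event1}, we have $T=t$ and $w\notin\Ccal'$, and $w$ is separated from $b$ during the search from $y$. Thus $\tilde Y_w^{(t)}=2\tilde M^w_{T_{wb}}\1_{\Acal_{wb}}$. By \eqref{eq:compare} at $r=T_{wb}$,
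\begin{equation}
Y_zY_w\le4M_t^zM_t^w+2M_t^z\,\tilde Y_w^{(t)}.
\end{equation}
This proves \eqref{eq:decomp} with $R_{zw}=\sum_t2M_t^z\1_{\Ecal_t}\tilde Y_w^{(t)}$. Finally, by \eqref{eq:restart}, \eqref{eq:event2} and \eqref{eq:half},
\begin{equation}
\E R_{zw}\le\tau(w,b)\sum_{t\ge0}\E\big[2M_t^z;\,T_{zw}=t,\ \Acal_{zw}\big]=\tau(a,z)\tau(z,w)\tau(w,b).
\end{equation}
This is the required bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gladkov}]
We may assume that $z\ne b$. In this proof only, we run the search with the rule that $v'$ always goes on top. Let $\sigma$ be the first time at which an entry $b$ is deleted from the stack. This stopping time is finite exactly when $b\in\Ccal$. Let $\pi_t=\P(T_{zb}=t,\ \Acal_{bz}\mid\Fcal_\sigma)$, which vanishes unless $t<\sigma<\infty$.

On the event $\{T_{zb}=t\}\cap\Acal_{bz}$, with $e_t=\{v,v'\}$, the vertex $b$ is on the side of $v'$ and $z$ is on the side of $v\in D_t$. By (R), time $\sigma$ occurs while the side of $b$ is being searched, so $z$ is still connected to $v$ in $U_\sigma$. These events are disjoint for different $t$, and $D_t$ increases with $t$. Therefore \eqref{eq:old} gives $\sum_{r\le t}\pi_r\le M_t^z$ when $t<\sigma<\infty$. By Lemma~\ref{lem:product},
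\begin{equation}
\tau(a,z)\tau(z,b)\ge\E\sum_t\pi_tM_t^z\ge\frac12\,\E\Big[\Big(\sum_t\pi_t\Big)^2\Big].
\end{equation}
The variable $\sum_t\pi_t$ has mean $\P(\Acal_{bz})$ and vanishes unless $b\in\Ccal$. By the Cauchy--Schwarz inequality,
\begin{equation}
\P(\Acal_{bz})^2\le2\,\tau(a,z)\tau(z,b)\tau(a,b).
\end{equation}
The same bound holds for $\Acal_{zb}$, and the lemma follows from $\tau(a,z,b)=\P(\Acal_{bz})+\P(\Acal_{zb})$.
\end{proof}

\begin{appendix}

\section{Approximate groups}

This appendix collects the results from additive combinatorics used in Section~\ref{sec:pf-decay}. A finite set $A_0\subset\Gamma$ is a \emph{$k$-approximate group} if it is symmetric, contains $o$, and $A_0A_0$ is covered by $k$ left translates of $A_0$. In the following three theorems, $k,L\ge2$ and the constants implicit in $O(\cdot)$ are absolute.
\begin{enumerate}[label=(\alph*)]
\item \emph{Noncommutative Balog--Szemer\'edi--Gowers theorem} \cite[Theorem~5.4]{Tao08}. If $A$ is finite and nonempty with $\norm{\1_A*\1_A}_2^2\ge|A|^3/L$, then there are an $L^{O(1)}$-approximate group $A_0$ and an $x\in\Gamma$ such that $|A_0|\le L^{O(1)}|A|$ and $|A\cap xA_0|\ge L^{-O(1)}|A|$.
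\item \emph{Breuillard--Green--Tao theorem} \cite[Theorem~1.6]{BGT12}. For each $k$ there is an $n(k)$ with the following property. Every $k$-approximate group is covered by $n(k)$ left cosets of a subgroup $H$, which has a finite normal subgroup $F$ such that $H/F$ is nilpotent of step at most $n(k)$ and is generated by at most $n(k)$ elements.
\item \emph{Weak polynomial Freiman--Ruzsa theorem} \cite[Theorem~1.3]{GGMT25}. If $A_1\subset\Z^d$ is finite and $|A_1+A_1|\le k|A_1|$, then some affine subspace of dimension $O(\log k)$ contains at least $k^{-O(1)}|A_1|$ points of $A_1$.
\end{enumerate}
We use (c) only for the explicit dependence on $q$ in Theorem~\ref{thm:decay}(i). Below, a finite group has growth dimension zero.

\begin{lemma}
\label{lem:structure}
For each $L\ge2$ there is a constant $C(L)$, independent of $\Gamma$, with the following property. If $A\subset\Gamma$ is finite and nonempty with $\norm{\1_A*\1_A}_2^2\ge|A|^3/L$, then there are a finitely generated subgroup $H$ and a $y_0\in\Gamma$ such that
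\begin{equation}
\dim H\le C(L),\qquad|A\cap y_0H|\ge|A|/C(L).
\end{equation}
If $\Gamma=\Z^d$, then $H$ can be chosen with $\dim H\le C_*\log L$, for an absolute constant $C_*$.
\end{lemma}

\begin{proof}
Take $A_0$ and $x$ from (a), and let $A_1=A\cap xA_0$. By (b), a fraction of $A_1$ which is bounded below in terms of $L$ lies in a single left coset of a subgroup $H$ as in (b). A nilpotent group of step at most $n$ with at most $n$ generators has growth dimension at most $\sum_{i=1}^nin^i$, by the Bass--Guivarc'h formula. Since $\dim H=\dim(H/F)$, this proves the first claim. If $\Gamma=\Z^d$, then $|A_1+A_1|\le|A_0+A_0|\le L^{O(1)}|A_1|$. We apply (c), and take $H$ to be the intersection of $\Z^d$ with the linear subspace parallel to the affine subspace that it provides.
\end{proof}

\end{appendix}

\end{document}
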